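\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,hyperref,titlesec}
\usepackage[margin=2cm]{geometry}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}[.]

\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rq}[Th]{Remark}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dr}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}

\title{Asymptotic completeness for axisymmetric collisionless plasmas}
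\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove modified scattering for every global axisymmetric solution to the relativistic Vlasov--Maxwell system arising from smooth localised data. There is no smallness assumption and the number of species is arbitrary. Almost every particle approaches a logarithmically corrected straight line, and along these lines the distribution functions converge strongly in $L^p$, $1\le p<\infty$, with no loss of mass. The same holds for all axisymmetric solutions to the Vlasov--Poisson system of plasma physics. The conserved canonical angular momentum makes the dilation identity scaling critical, and a normal form allows us to close the estimates with only $L^2$ control of the electromagnetic field.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is the large time behaviour of collisionless plasmas of arbitrary size. Our main model is the relativistic Vlasov--Maxwell system
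\begin{equation}\label{VM}\tag{VM}
\begin{cases}
\partial_t f_\alpha+\widehat v\cdot\nabla_x f_\alpha+\kappa_\alpha(E+\widehat v\times B)\cdot\nabla_v f_\alpha=0,\qquad 1\le\alpha\le N,\\
\partial_tE=\nabla\times B-j,\qquad \partial_tB=-\nabla\times E,\qquad \nabla\cdot E=\rho,\qquad \nabla\cdot B=0,
\end{cases}
\end{equation}
posed for $(x,v)\in\R^3\times\R^3$, with the following notation.
\begin{itemize}
\item The species $\alpha$ has mass $m_\alpha>0$, charge $e_\alpha\in\R$ and distribution function $f_\alpha\ge0$. We set $\kappa_\alpha=e_\alpha/m_\alpha$.
\item The variable $v$ is the momentum per unit mass, $\langle v\rangle=\sqrt{1+|v|^2}$, and $\widehat v=v/\langle v\rangle$ is the velocity.
\item The field is $F=(E,B)$, and its sources are $(\rho,j)=\sum_\alpha e_\alpha\int(1,\widehat v)f_\alpha\dr v$.
\end{itemize}
We also treat the Vlasov--Poisson system
\begin{equation}\label{VP}\tag{VP}
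\partial_t f_\alpha+v\cdot\nabla_x f_\alpha+\kappa_\alpha E\cdot\nabla_v f_\alpha=0,\qquad E=\nabla\Delta^{-1}\rho ,
\end{equation}
which for $N=1$ is the repulsive system considered in \cite{Bi26}.

Smooth compactly supported data generate global solutions to \eqref{VP} \cite{Pf,LP}. For \eqref{VM} with one species, global regularity was recently obtained for cylindrically symmetric data \cite{XW} and for general data \cite{OAI}. These theorems do not describe the solution as $t\to+\infty$.

\subsection{Modified scattering and the large data problem}
Small solutions disperse, and $f_\alpha$ converges along straight lines corrected by a term of size $\log t$. For \eqref{VP}, see \cite{CK,IPWW,FOPW}. For \eqref{VM}, decay goes back to \cite{GS87}, modified scattering was proved in \cite{Bi22,PBA,Br1}, and a scattering map was built in \cite{Bi23}. The correction cannot be omitted in general \cite{Br2}. Bigorgne \cite{Bi26} showed that the data for which the one-species Vlasov--Poisson system scatters form an open set, on which the inverse wave operator is a homeomorphism. He also raised the question of extending this theory to \eqref{VM}.

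The basic question left open is whether \emph{every} plasma scatters. We call this property asymptotic completeness, always with respect to the modified dynamics. For arbitrary data, the following is available.
\begin{itemize}
\item One-species solutions with spherical symmetry decay at the optimal rate and scatter \cite{Ho,Pa1}. There is no magnetic field in this class. Perturbations of such solutions are studied in \cite{Sch,Re,Bi26}, and a point charge is added in \cite{Br3}.
\item Solutions to \eqref{VP} satisfy $\|E(t)\|_{L^2}\lesssim t^{-1/2}$ \cite{IR,Pe}, and for $N=1$ their velocity support is bounded \cite{ZW}. They scatter if one assumes that $\|E(t)\|_{L^\infty}\lesssim t^{-a}$ for some $a>5/3$ \cite{Pa2}.
\end{itemize}
To our knowledge, the literature contains no asymptotic completeness result beyond spherical symmetry, and none for particles of both signs, even in spherical symmetry. We establish it here in the axisymmetric class. This class allows swirl, poloidal and toroidal magnetic fields, and electromagnetic radiation.

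\subsection{Statement of the main results}

\begin{Def}
A solution to \eqref{VM} on $\R_+$ is admissible if
\begin{itemize}
\item it is smooth, $F\in C^0(\R_+,L^2)$, and each $f_\alpha$ has compact support in $(x,v)$, locally uniformly in $t$;
\item $\langle x\rangle\big(F(0)-F^{\mathrm{st}}\big)\in L^2(\R^3)$, where $F^{\mathrm{st}}=(\nabla\Delta^{-1}\rho(0),0)$ is the electrostatic field of the initial charge.
\end{itemize}
It is axisymmetric if $f_\alpha(t,Ox,Ov)=f_\alpha(t,x,v)$, $E(t,Ox)=OE(t,x)$ and $B(t,Ox)=OB(t,x)$ for every rotation $O$ about the $x_3$-axis.
\end{Def}

To $Q\in L^1(\R^3_v)$ we associate the asymptotic potential
\begin{equation}\label{eq:phi}
\phi_\infty[Q](v)=-\frac1{4\pi}\int_{\R^3}\frac{\Gamma}{\sqrt{\Gamma^2-1}}\,Q(w)\dr w,\qquad \Gamma=\langle v\rangle\langle w\rangle-v\cdot w .
\end{equation}
Its gradient is locally integrable and is given by differentiating under the integral sign.

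\begin{Th}\label{Th1}
Consider any admissible axisymmetric solution to \eqref{VM}. There exist $f_{\alpha,\infty}\in L^1\cap L^\infty(\R^6)$ such that the following holds with $Q=\sum_\alpha e_\alpha\int f_{\alpha,\infty}\dr x$ and $\phi_\infty=\phi_\infty[Q]$.
\begin{enumerate}[label=(\Alph*)]
\item\label{A} \textnormal{Asymptotics of the particles.} For almost every characteristic $(X,V)$ issued from $\{f_\alpha(0)>0\}$, there is $(X_\infty,V_\infty)\in\R^6$ such that, as $t\to+\infty$,
\[
X(t)=X_\infty+t\widehat V_\infty-\kappa_\alpha\nabla_v\phi_\infty(V_\infty)\log t+o(1),\qquad
\widehat V(t)=\widehat V_\infty-\frac{\kappa_\alpha}{t}\nabla_v\phi_\infty(V_\infty)+o\Big(\frac1t\Big).
\]
\item\label{B} \textnormal{Modified scattering.} For every $1\le p<\infty$,
\[
\lim_{t\to+\infty}\big\|f_\alpha\big(t,x+t\widehat v-\kappa_\alpha\nabla_v\phi_\infty(v)\log t,v\big)-f_{\alpha,\infty}(x,v)\big\|_{L^p(\R^3_x\times\R^3_v)}=0 .
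\]
In particular, $f_{\alpha,\infty}$ has the same mass as $f_\alpha(0)$, and is equimeasurable with it.
\item\label{C} \textnormal{Self-similar field.} The rescaled field $t^2F(t,t\,\cdot)$ converges weakly in $L^2_{\mathrm{loc}}(\{|q|<1\})$ to the superposition \eqref{eq:FF} of boosted Coulomb fields generated by $Q$.
\end{enumerate}
\end{Th}

For one species, \cite[Theorem~1.1]{OAI} provides a unique global smooth solution, with compact phase space support on bounded time intervals, whenever $0\le f(0)\in C_c^\infty$ and $F(0)\in L^2$ has bounded derivatives of all orders and satisfies the constraints. Uniqueness propagates the symmetry. This gives the following consequence, which is our only use of \cite{OAI}.

\begin{Cor}
Let $N=1$. Any such datum which is axisymmetric and satisfies $\langle x\rangle(F(0)-F^{\mathrm{st}})\in L^2$ generates a global solution for which \ref{A}--\ref{C} hold.
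\end{Cor}

\begin{Th}\label{Th2}
Consider the solution to \eqref{VP} arising from any axisymmetric data $0\le f_\alpha(0)\in C_c^\infty(\R^6)$. Then \ref{A} and \ref{B} hold with $\widehat v$ replaced by $v$ and $\phi_\infty=\Delta^{-1}Q$. Moreover, $t^2E(t,t\,\cdot)$ converges weakly in $L^2$ to $\nabla\phi_\infty$.
\end{Th}

\begin{Rq}
We do not solve the problem for data without symmetry. We also prove neither uniform decay nor regularity of $f_{\alpha,\infty}$, so we do not claim that the data of Theorem \ref{Th2} lie in the range of the smooth wave operator of \cite{Bi26}. Statement \ref{C} concerns the interior of the light cone, and scattering of the radiation in the energy norm is not addressed. For $N\ge2$, global existence is a hypothesis of Theorem \ref{Th1}.
\end{Rq}

\subsection{Strategy of the proof}
Along a characteristic, set $q=X/t$ and $Y=X-t\widehat V$. Scattering amounts to controlling $Y$. Suppose that $|Y|\le b$ at time $t$. Since $\dot q=-Y/t^2$, the point $q$ can still move by about $b/t$, and on this scale the particles may concentrate. By Liouville's theorem their density in the variable $q$ is at most $b^3$. Such a concentration changes $Y$ by $b^4/t$ over a dyadic time interval, which is harmless only if $b\ll t^{1/3}$. However, the dilation identity \cite{GS84,IR,Pe} only gives $b\lesssim t^{1/2}$, in the mean.

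The symmetry closes this gap exactly. Away from the axis, the canonical angular momentum confines one component of the momentum, whatever the size of the field. The density is then at most $b^2$, and the threshold becomes $b\ll t^{1/2}$. The dissipative term in the dilation identity provides the missing smallness. The same conservation law shows that almost no particle has its limiting velocity on the axis. Confining one component of the momentum is a classical device for global existence \cite{GSch,LS}. Here it is applied at timelike infinity.

Two further difficulties arise.
\begin{itemize}
\item We have no pointwise bound on the field. We therefore never estimate the worst characteristic. We bound the \emph{mass} of those which cross a slowly growing barrier, by integrating the force over the particles that have not yet crossed it. By Fubini's theorem, the particles creating the force then enter only through their total mass. This is in the spirit of Crippa and De Lellis \cite{CDL}.
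\item The radiation is controlled only in $L^2$. Since the particles under consideration are uniformly slower than light, its rough part is a total derivative along their trajectories. This absence of resonance underlies \cite{GS86,KS,BGP}, and Jabin and Masmoudi \cite{JM} used it to construct flows in rough vacuum fields. We need a version which is uniform in time. Applied to pairs of trajectories, together with the maximal function technique of \cite{CDL}, it also excludes mixing at infinity and yields strong convergence.
\end{itemize}

\subsection{Outline of the paper}
\begin{itemize}
\item \textbf{Section \ref{Sec2}} contains the dilation estimate and the proof of the weak convergence of the field.
\item \textbf{Section \ref{Sec3}} constructs the normal form.
\item \textbf{Section \ref{Sec4}}, the only one in which the symmetry is used, shows that $|Y|$ grows slowly for almost every particle.
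\item \textbf{Section \ref{Sec5}} concludes the proof of Theorem \ref{Th1}.
\item \textbf{Section \ref{Sec6}} proves Theorem \ref{Th2}.
\end{itemize}

\section{Preliminaries}\label{Sec2}

\subsection{Notations}
We fix a solution as in Theorem \ref{Th1}. A translation in time composes the profiles in \ref{B} with shears which converge almost everywhere, and does not affect the statements. We therefore pose the data at a time $t_0\ge2$ for which they are supported in $\{|x|\le t_0-1\}$. The particles then remain in $\{|x|\le t-1\}$.

Let $\Omega$ be the disjoint union of the sets $\{f_\alpha(t_0)>0\}$, whose points we call labels. We equip it with the finite measure $\m$ equal to $m_\alpha f_\alpha(t_0)\dr x\dr v$ on each of them, and we view $\kappa$ as a bounded function on $\Omega$. To the characteristic $(X,V)$ issued from a label we associate
\[
U=\widehat V,\qquad q=X/t,\qquad Y=X-tU .
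\]
With $\J(w)F=\sqrt{1-|w|^2}\,\big(E+w\times B-(w\cdot E)w\big)$, we have
\begin{equation}\label{eq:char}
\dot U=\kappa\,\J(U)F(t,X),\qquad \dot Y=-t\kappa\,\J(U)F(t,X),\qquad \dot q=-Y/t^2 .
\end{equation}
Let $\varrho=\sum_\alpha m_\alpha\int f_\alpha\dr v$. Conservation of mass and energy, and the boundedness of $f_\alpha$, give the usual estimates
\begin{equation}\label{eq:energy}
\int_\Omega\langle V\rangle\dr\m+\|\varrho(t)\|_{L^1}+\|\varrho(t)\|_{L^{4/3}}\lesssim1 .
\end{equation}

Extend the trajectories to $t\le t_0$ by keeping the particles at rest, and let $F^{\mathrm{ret}}$ be the retarded field of the resulting conserved current. It equals $F^{\mathrm{st}}$ for $t\le t_0$ and for $|x|>t-1$. Thus $F^{\mathrm{vac}}=F-F^{\mathrm{ret}}$ solves the vacuum equations, and $\langle x\rangle F^{\mathrm{vac}}(t_0)\in L^2$.

Throughout, $\delta=1/100$ and $\theta\in(0,1)$ is a parameter. Implicit constants may depend on the solution and on $\theta$. For $0<b\le\sqrt t$, we set
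\[
\cR_t(b)=\{(x,v)\,:\ |\widehat v|\le\theta,\ |x-t\widehat v|\le b\},
\]
and we use the same symbol for the set of characteristics lying in this region at time $t$. A \emph{family} is a set of characteristics endowed with a finite measure, whose law in phase space has a bounded density. By Liouville's theorem, this bound does not depend on time. The main example is $(\Omega,\m)$. For any family, the spatial density of the characteristics in $\cR_t(b)$ is $\lesssim(b/t)^3$. H\"older's inequality then gives
\begin{equation}\label{eq:mean}
\int_{\cR_t(b)}|u(X(t))|\lesssim (b/t)^{3/p}\,\|u\|_{L^p(\R^3)},\qquad 1\le p\le\infty .
\end{equation}

\subsection{The dilation estimate}

\begin{Pro}\label{Prodil}
Let $D(t)=\int_t^\infty|Y(s)|^2s^{-2}\dr s$. For all $t\ge t_0$,
\[
\int_{|x|\le t}(t-|x|)|F|^2\dr x+\frac1t\int_\Omega|Y(t)|^2\dr\m+\int_\Omega D(t_0)\dr\m\lesssim1 .
\]
\end{Pro}
\begin{proof}
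Let $\tau=\sqrt{t^2-|X|^2}$ and $L=t\langle V\rangle-X\cdot V$. Since $2(1-U\cdot q)=|U-q|^2+\langle V\rangle^{-2}+\tau^2/t^2$, we have
\begin{equation}\label{eq:L}
L-\tau\ge\frac{\langle V\rangle|Y|^2}{2t}.
\end{equation}
Moreover $\dot\tau=L/(\tau\langle V\rangle)$, so that
\[
\ddt(L-\tau)=-\frac{L-\tau}{\tau\langle V\rangle}+\kappa\big(tU\cdot E-X\cdot(E+U\times B)\big).
\]
Set $e=|F|^2/2$ and $\mathcal D(t)=\int_{|x|\le t}\big(te-x\cdot(E\times B)\big)\dr x$, which dominates $\int_{|x|\le t}(t-|x|)e\dr x$. The Maxwell stress $e\,\mathrm{Id}-E\otimes E-B\otimes B$ has trace $e$. The balance laws for energy and momentum thus give
\begin{equation}\label{eq:D}
\dot{\mathcal D}=-\int\big(tj\cdot E-x\cdot(\rho E+j\times B)\big)\dr x+t\int_{|x|=t}\Big|E_{\tan}+\frac x{|x|}\times B\Big|^2\dr S ,
\end{equation}
where $E_{\tan}$ is the part of $E$ tangent to the sphere. The force terms cancel in the derivative of $\mathcal D+\int(L-\tau)\dr\m$. By \eqref{eq:L} and $\tau\le t$, it only remains to check that the last term in \eqref{eq:D} is integrable in time.

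On $\{|x|=t\}$ we have $F=F^{\mathrm{st}}+F^{\mathrm{vac}}$. The tangential part of $F^{\mathrm{st}}$ is $O(t^{-3})$, which is enough. For $F^{\mathrm{vac}}$, apply \eqref{eq:D} without sources. It suffices to bound the corresponding quantity $\mathcal D(t)$ from above. The integral of $te-x\cdot(E\times B)$ over $\R^3$ is conserved, so that $\mathcal D(t)\le C+\int(|x|-t)_+e\dr x$. The last integral is finite and nonincreasing.
\end{proof}

\begin{Cor}\label{Corvel}
For almost every label, $q(t)$ converges to a limit $U_\infty=\widehat V_\infty$ with $|U_\infty|<1$, and
\begin{equation}\label{eq:q}
|q(t)-U_\infty|\le\sqrt{D(t)/t},\qquad\qquad \int_\Omega\big(|q(t)-U_\infty|+|U(t)-U_\infty|\big)\dr\m\lesssim t^{-1/2}.
\end{equation}
Moreover, there is a sequence $T_n\to+\infty$ such that $|Y(T_n)|/\sqrt{T_n}\to0$ in measure.
\end{Cor}
\begin{proof}
The estimates follow from $\dot q=-Y/t^2$, $U=q-Y/t$ and the Cauchy--Schwarz inequality. Fatou's lemma and \eqref{eq:energy} give $|U_\infty|<1$. Finally, $t^{-1}\int|Y|^2\dr\m$ is integrable with respect to $\mathrm dt/t$.
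\end{proof}

\subsection{The self-similar field}
A unit charge on the line $x=tu$ generates the field $t^{-2}\KK(x/t,u)$, where $\KK=(\KK_E,u\times\KK_E)$. We define $\FF$ by superposition:
\begin{equation}\label{eq:FF}
\KK_E(q,u)=\frac{(1-|u|^2)(q-u)}{4\pi\big(|q-u|^2-|q\times u|^2\big)^{3/2}},\qquad\qquad \FF(q)=\int_\Omega\kappa\,\KK(q,U_\infty)\dr\m .
\end{equation}
Fix $\theta'<1$. As $|q\times u|\le|q||q-u|$, we have $|\KK|\lesssim|q-u|^{-2}$ and $|\nabla_q\KK|\lesssim|q-u|^{-3}$, uniformly for $|q|\le\theta'$ and $|u|<1$. We set
\[
\cC(v)=\J(\widehat v)\FF(\widehat v).
\]
Direct computations give $\J(q)\KK(q,u)=(1-|q|^2)^{3/2}\KK_E(q,u)$ and $\Gamma^2-1=\langle v\rangle^2\langle w\rangle^2\big(|\widehat v-\widehat w|^2-|\widehat v\times\widehat w|^2\big)$. Hence
\begin{equation}\label{eq:ident}
\cC=\nabla_v\phi_\infty[Q]\quad\text{if the image of $\kappa\m$ under $V_\infty$ is $Q\dr v$.}
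\end{equation}

Let $\varphi\ge0$ be smooth, even, supported in the unit ball and of integral one. Set $\varphi_\varepsilon=\varepsilon^{-3}\varphi(\cdot/\varepsilon)$ and $\FF_\varepsilon=\varphi_\varepsilon*\FF$. For $|q|\le\theta'$ and small $\varepsilon$, the bounds on $\KK$ give
\begin{equation}\label{eq:Feps}
|\FF_\varepsilon(q)|\lesssim\int_\Omega\frac{\mathrm d\m}{|q-U_\infty|^2},\qquad\qquad |\FF_\varepsilon(q)|+|\nabla\FF_\varepsilon(q)|\lesssim\varepsilon^{-3}.
\end{equation}
They also give $|\varphi_\varepsilon*\KK-\KK|\lesssim|q-u|^{-2}\min(1,\varepsilon/|q-u|)$. Summing over dyadic values of $|q-u|$, we see that for any measure $\nu$ on $\{|q|\le\theta'\}$,
\begin{equation}\label{eq:frost}
\nu(B(z,r))\le\Lambda r^{5/2}\ \text{ for all } z,r\quad\Longrightarrow\quad\int|\FF_\varepsilon-\FF|\dr\nu\lesssim\Lambda\varepsilon^{1/2}.
\end{equation}
Under this condition, the integral defining $\FF$ converges absolutely $\nu$-almost everywhere.

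\begin{Lem}\label{Lemweak}
If $\zeta$ is smooth and supported in $\{|q|\le\theta'\}$, then for large $t$,
\[
\Big|\int\big(t^2F(t,tq)-\FF(q)\big)\zeta(q)\dr q\Big|\lesssim t^{-1/2}\|\zeta\|_{C^2}.
\]
\end{Lem}
\begin{proof}
By the strong Huygens principle, the $L^2$ norm of $F^{\mathrm{vac}}(t)$ on $\{|x|\le\theta't\}$ is controlled by that of its data on $\{|x|\ge(1-\theta')t-t_0\}$, which is $O(t^{-1})$. The contribution of $F^{\mathrm{vac}}$ is therefore $O(t^{-1/2}\|\zeta\|_{L^2})$.

The field $t^2F^{\mathrm{ret}}(t,t\,\cdot)$ is the retarded field at time $1$ of the trajectories $s\mapsto X(ts)/t$. Writing it in terms of the retarded potentials, its pairing with $\zeta$ takes the form
\[
\int_\Omega\kappa\int_{-\infty}^1\mathcal A\big(s,X(ts)/t,U(ts)\big)\dr s\dr\m .
\]
Here $\mathcal A(s,x,u)$ is affine in $u$, and its coefficients are components of $\frac{\sin((1-s)|\nabla|)}{|\nabla|}\nabla\zeta$ and $\cos((1-s)|\nabla|)\zeta$. By Kirchhoff's formula, they vanish when $s+|x|<1-\theta'$, and their $C^1_x$ norms are $\lesssim\|\zeta\|_{C^2}$ for $0\le s\le1$. The same expression for the lines $s\mapsto sU_\infty$ gives the pairing of $\FF$ with $\zeta$. For large $t$, only the times $(1-\theta')/4\le s\le1$ contribute in either case, and we conclude by \eqref{eq:q}.
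\end{proof}

By Proposition \ref{Prodil}, $t^2F(t,t\,\cdot)$ is bounded in $L^2_{\mathrm{loc}}(\{|q|<1\})$. Statement \ref{C} follows once we know that the law of $V_\infty$ is the one given in Theorem \ref{Th1}.

\section{A normal form for the Lorentz force}\label{Sec3}

From now on, $t$ is large in terms of $\theta$, and
\[
\varepsilon=t^{-1/12},\qquad R=t\varepsilon=t^{11/12}.
\]

\subsection{Decomposition of the field}

\begin{Pro}\label{Pronf}
There are smooth fields $F^\flat$, $\Theta_w$, $\Phi_w$, depending smoothly on $|w|\le\theta$, and nonnegative, locally bounded functions $\fa,\fp,\fh,\fk$ of $(t,x)$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{i} For $|x|\le\theta t+\sqrt t$, we have $|F|\le\fh$ and
\[
F=F^\flat+(\partial_t+w\cdot\nabla)\Theta_w+\Phi_w,\qquad\qquad \big|t^2F^\flat(t,x)-\FF_\varepsilon(x/t)\big|\lesssim t^{-1/12}.
\]
\item\label{ii} We have $|\Theta_w|+|\partial_w\Theta_w|\le\fa$, $|\nabla\Theta_w|\le\fh$ and $|\Phi_w|\lesssim\fp$. Along any curve of speed at most $1$, the function $\fa$ is locally Lipschitz and $|\dot\fa|\lesssim\fh+\fp$.
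\item\label{iii} At each time, for $u\in\{\Theta_w,\partial_w\Theta_w\}$ and $u'=F^\flat+\Phi_w$,
\[
|u(x_1)-u(x_2)|\lesssim|x_1-x_2|\big(\fh(x_1)+\fh(x_2)\big),\qquad |u'(x_1)-u'(x_2)|\lesssim|x_1-x_2|\big(\fk(x_1)+\fk(x_2)\big).
\]
\item\label{iv} We have $\fp\le|x|^{-2}*S$ for some $S\ge0$ with $\|S(t)\|_{L^1}\lesssim1$, and
\[
\|\fh\|_{L^2}+\|\fa\|_{L^6}\lesssim t^{-1/2},\qquad\|\fa\|_{L^2}\lesssim t^{5/12},\qquad\|\fp\|_{L^1}\lesssim t^{11/12},\qquad\|\fk\|_{L^{4/3}}\lesssim1 .
\]
\end{enumerate}
\end{Pro}
\begin{proof}
Let $\chi\in C_c^\infty(\{|q|<1\})$ be equal to $1$ near $\{|q|\le\theta\}$, and let $\widetilde F=\chi(x/t)F$. Proposition \ref{Prodil} gives $\|\widetilde F\|_{L^2}\lesssim t^{-1/2}$. With $\mathcal M(E,B)=(\nabla\times B,-\nabla\times E)$, the Maxwell equations become
\[
\partial_t\widetilde F=\mathcal M\widetilde F+S_1,\qquad\nabla\cdot\widetilde F=S_2,\qquad |S_1|+|S_2|\lesssim S\coloneqq\big(\varrho+t^{-1}|F|\big)\mathbf 1_{x/t\in\operatorname{supp}\chi},
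\]
where the divergence acts on $E$ and $B$ separately. By \eqref{eq:energy} and Proposition \ref{Prodil}, $\|S\|_{L^1}+\|S\|_{L^{4/3}}\lesssim1$.

Write $u^\sharp=u-\varphi_R*u$, and set $F^\flat=\varphi_R*\widetilde F$ and $F^\sharp=\widetilde F-F^\flat$. Lemma \ref{Lemweak}, applied to $\varphi_\varepsilon(x/t-\cdot)$, gives the estimate in \ref{i}, since $t^{-1/2}\varepsilon^{-5}=t^{-1/12}$. We have $\partial_t\varphi_R=t^{-1}\psi_R$, where $\psi$ is smooth, even, supported in the unit ball and of mean zero. Therefore
\[
\partial_tF^\sharp=\mathcal MF^\sharp+S_3,\qquad\nabla\cdot F^\sharp=S_2^\sharp,\qquad S_3\coloneqq S_1^\sharp-t^{-1}\psi_R*\widetilde F .
\]
Let $\mathbb P$ be the projection on divergence free fields, on which $\mathcal M^2=\Delta$. As $|w|\le\theta<1$, the operator
\[
N_w=\big(\Delta-(w\cdot\nabla)^2\big)^{-1}(\mathcal M-w\cdot\nabla)\,\mathbb P
\]
is a Fourier multiplier which is homogeneous of degree $-1$, smooth away from the origin and smooth in $w$. It satisfies $N_w(\mathcal M+w\cdot\nabla)=\mathbb P$. We define
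\[
\Theta_w=N_wF^\sharp,\qquad\qquad\Phi_w=\nabla\Delta^{-1}S_2^\sharp-N_wS_3 .
\]
Then $(\partial_t+w\cdot\nabla)\Theta_w=\mathbb PF^\sharp+N_wS_3$, which gives the identity in \ref{i}.

The kernel $K$ of any of the operators $N_w$, $\partial_wN_w$, $\nabla\Delta^{-1}$ is homogeneous of degree $-2$ and smooth away from the origin. Since $\varphi$ and $\psi$ are even, Taylor's formula gives
\[
|K-\varphi_R*K|+|\psi_R*K|\lesssim k_R(x)\coloneqq|x|^{-2}\langle x/R\rangle^{-2},\qquad\|k_R\|_{L^1}\lesssim R .
\]
Denoting by $M$ the Hardy--Littlewood maximal operator, we set
\begin{gather*}
\fa=\sup_w\big(|\Theta_w|+|\partial_w\Theta_w|\big),\qquad\fp=k_R*S,\qquad\fk=M\Big[|\nabla F^\flat|+\sup_w|\nabla\Phi_w|\Big],\\
\fh=|\widetilde F|+M\Big[\sup_w\sum_{i=0,1}\big(|\nabla\partial_w^i\Theta_w|+|\partial_w^iN_w\mathcal MF^\sharp|\big)\Big].
\end{gather*}
Property \ref{ii} follows from the kernel bound and from $\partial_t\Theta_w=N_w\mathcal MF^\sharp+N_wS_3$. Property \ref{iii} is the classical inequality $|u(x_1)-u(x_2)|\lesssim|x_1-x_2|\big(M|\nabla u|(x_1)+M|\nabla u|(x_2)\big)$, see \cite{Haj}.

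As $\fa\lesssim k_R*|\widetilde F|$, the bounds on $\fa$ and $\fp$ follow from the Young and Hardy--Littlewood--Sobolev inequalities. For $\fh$ and $\fk$, the Sobolev embedding in $w$ replaces the suprema by integrals of finitely many $w$-derivatives. It then remains to use the boundedness on $L^2$ and $L^{4/3}$ of $M$ and of smooth multipliers of degree $0$, together with $\|\nabla F^\flat\|_{L^{4/3}}\lesssim R^{-1}t^{1/4}\le1$.
\end{proof}

\subsection{Estimates along the characteristics}
In what follows, $\fa,\fp,\fh,\fk$ and $F^\flat$ are evaluated at $(t,X(t))$.

\begin{Lem}\label{Lemnf}
While a characteristic lies in $\cR_t(\sqrt t)$, the function $Z=t\kappa\,\J(U)\Theta_U(t,X)$ satisfies $|Z|\lesssim t\fa$, and
\begin{align}
\ddt(Y+Z)&=-t\kappa\,\J(U)F^\flat+O\big(\fa+t\fp+t\fa\fh\big),\label{eq:YZ}\\
\Big|\ddt\min(t\fa,1)^2\Big|&\lesssim\fe\coloneqq\fa+t\fp+t^2\fa\fh .\label{eq:ta}
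\end{align}
For any family of characteristics,
\begin{equation}\label{eq:e}
\int_{\cR_t(t^\delta)}\fe\lesssim t^{-21/20}.
\end{equation}
\end{Lem}
\begin{proof}
Insert \ref{i}, with $w=U$, in \eqref{eq:char}. The term $(\partial_t+U\cdot\nabla)\Theta_U$ cancels with the corresponding part of $\dot Z$. The other parts of $\dot Z$ are $Z/t=O(\fa)$ and $O(t\fa|\dot U|)$, where $|\dot U|\lesssim\fh$. This proves \eqref{eq:YZ}, while \eqref{eq:ta} follows from \ref{ii}. Finally, apply \eqref{eq:mean} to $\fa\in L^2$, $\fp\in L^1$ and $\fa\fh\in L^1$, the latter having norm $\lesssim t^{-1/12}$. Each term is $\lesssim t^{3\delta-13/12}\le t^{-21/20}$.
\end{proof}

\section{Control of the characteristics}\label{Sec4}

\subsection{Consequences of the symmetry}
Let $(r,\vartheta,x_3)$ be the cylindrical coordinates and $x_\perp=(x_1,x_2)$. The magnetic flux function
\[
\mathcal F(t,x)=\frac1{2\pi}\int_{|y_\perp|\le r}B_3(t,y_\perp,x_3)\dr y_\perp
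\]
satisfies $\partial_r\mathcal F=rB_3$, $\partial_3\mathcal F=-rB_r$ and $\partial_t\mathcal F=-rE_\vartheta$, by $\nabla\cdot B=0$ and Faraday's law. Since $\ddt(X\times V)_3=\kappa r(E_\vartheta+U_3B_r-U_rB_3)$, the canonical angular momentum
\[
\ell=(X\times V)_3+\kappa\,\mathcal F(t,X)
\]
is constant along each characteristic. Evaluating it at $t_0$, we see that $\ell$ is bounded on $\Omega$ and that $\ell\ne0$ almost everywhere. We fix $0<\theta_0<\theta$.

\begin{Lem}\label{Lemaxis}
For almost every label, $U_\infty$ does not lie on the axis.
\end{Lem}
\begin{proof}
Let $A$ be the set of labels for which $U_\infty$ is on the axis and $|U_\infty|\le\theta_0$. On $A$, we have $|X_\perp(t)|\le\sqrt{tD(t)}$ by \eqref{eq:q}. Let $T=T_n$, and let $A_n\subset A$ consist of the labels which lie in $\cR_T(\sqrt T)$ and satisfy $|X_\perp(T)|\le\sqrt T$. By Corollary \ref{Corvel}, $\m(A\setminus A_n)\to0$.

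Set $\beta(x_3)^2=\int_{|x_\perp|\le\sqrt T}|B(T,x)|^2\dr x_\perp$. Since $X\times V=-\langle V\rangle X\times Y/T$, we have on $A_n$
\begin{equation}\label{eq:ell}
|\ell|\lesssim\frac{|X_\perp||Y|}T+|X_\perp|\,\beta(X_3)\le\sqrt{D(T)}\,\big(1+\sqrt T\beta(X_3)\big).
\end{equation}
The spatial density of $A_n$ is $\lesssim T^{-3/2}$, and $\int_{|x_3|\le\theta T+\sqrt T}\beta^2\dr x_3\lesssim T^{-1}$ by Proposition \ref{Prodil}. Hence
\[
\int_{A_n}\beta(X_3)\dr\m\lesssim T^{-3/2}\cdot T\int_{|x_3|\le\theta T+\sqrt T}\beta\dr x_3\lesssim T^{-1/2}.
\]
The last factor in \eqref{eq:ell} is thus bounded in $L^1(A_n)$, whereas $D(T)\to0$ almost everywhere. It follows that $\ell=0$ almost everywhere on $A$, so that $\m(A)=0$. We conclude by letting $\theta_0,\theta\to1$.
\end{proof}

Let $r_0>0$ and let $\Omega_0$ be the set of labels for which $|U_\infty|\le\theta_0$ and $U_\infty$ is at distance at least $r_0$ from the axis. In the rest of this section, constants may depend on $\theta_0$ and $r_0$.

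\begin{Lem}\label{Lemslab}
For large $t$, all $0<b\le\sqrt t$ and all balls $B(z,r)$,
\[
\m\big\{\omega\in\Omega_0\,:\ |q(t)-U_\infty|\le t^{-1/2},\ |Y(t)|\le b,\ q(t)\in B(z,r)\big\}\lesssim b^2r^3 .
\]
\end{Lem}
\begin{proof}
These labels lie in $\cR_t(b)$ and satisfy $|X_\perp|\ge r_0t/2$. Fix the species and the position $X=x$. Then $V$ belongs to a ball of radius $O(b/t)$. Since $\ell$ is bounded and $\mathcal F(t,x)$ does not depend on $V$, the component $V_\vartheta$ belongs to an interval of length $O(1/t)$. The spatial density is therefore $\lesssim b^2t^{-3}$, and we integrate it over a ball of radius $tr$.
\end{proof}

\subsection{The barrier argument}

\begin{Pro}\label{Probarrier}
For almost every label, $|Y(t)|=O(t^{\delta/2})$ as $t\to+\infty$.
\end{Pro}
\begin{proof}
By Lemma \ref{Lemaxis}, it suffices to consider $\Omega_0$. Let $0<\eta<1/3$. No implicit constant below depends on $\eta$ or $n$. Choose $T_*$ so large that
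\[
\Omega_1=\{\omega\in\Omega_0\,:\ D(T_*)\le\eta^2\}
\]
satisfies $\m(\Omega_0\setminus\Omega_1)\le\eta$. On $\Omega_1$, we have $|q(t)-U_\infty|\le t^{-1/2}$ for all $t\ge T_*$. In particular, such a label lies in $\cR_t(b)$ as soon as $|Y(t)|\le b\le\sqrt t$.

\medskip\noindent\textit{Step 1. The limiting velocities do not concentrate.} We claim that
\begin{equation}\label{eq:noconc}
\m\{\omega\in\Omega_1\,:\ U_\infty\in B(z,r)\}\lesssim\eta^2r,\qquad r\le T_*^{-1/2}.
\end{equation}
Let $t=r^{-2}$. Every label in $\Omega_1$ satisfies $\int_t^{2t}|Y|^2\dr s\le4\eta^2t^2$, so that $|Y(s)|\le3\eta\sqrt t$ for at least half of the times $s\in[t,2t]$. If $U_\infty\in B(z,r)$, then $q(s)\in B(z,2r)$ for all these times. Averaging Lemma \ref{Lemslab} over $s$ gives the bound $\eta^2tr^3=\eta^2r$.

\medskip\noindent\textit{Step 2. The barrier.} Let $T=T_n\ge T_*$, and set
\[
b_0=\eta\sqrt T,\qquad b(t)=b_0(t/T)^{\delta/2}\le\sqrt t,\qquad\mathcal Q=\frac{|Y+Z|}b+\Big(\frac{t\fa}b\Big)^4 .
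\]
Since $|Z|\lesssim t\fa$, there is $c_0\in(0,1)$ such that $\mathcal Q\le c_0$ implies $|Y|\le b/2$. Let $G$ be the set of labels in $\Omega_1$ with $|Y(T)|\le b_0$ and $\mathcal Q(T)\le c_0/2$. By \eqref{eq:mean} with $p=6$, we have $\int_{\cR_T(\sqrt T)}T\fa\dr\m\lesssim T^{1/4}$. Together with Corollary \ref{Corvel}, this shows that $\m(\Omega_1\setminus G)\to0$ as $n\to\infty$.

Let $G_t$ be the set of labels in $G$ for which $|Y|\le b$ and $\mathcal Q\le c_0$ on $[T,t]$, and let $G_\infty=\bigcap_tG_t$. A label can leave $G_t$ only when $\mathcal Q$ reaches $c_0$. Consequently,
\begin{equation}\label{eq:exit}
\m(G\setminus G_\infty)\le\frac2{c_0}\int_T^\infty\int_{G_t}(\dot{\mathcal Q})_+\dr\m\dr t .
\end{equation}

\medskip\noindent\textit{Step 3. The potential of the remaining particles.} Let $\nu_t$ be the image of $\m|_{G_t}$ under $q(t)$. We estimate
\[
\mathcal P(t)\coloneqq\sup_z\int\frac{\mathrm d\nu_t(q)}{|q-z|^2}=\sup_z\int_0^\infty\frac{2\,\nu_t(B(z,r))}{r^3}\dr r .
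\]
If $T^{-1/2}\le r\le T_*^{-1/2}/2$, the labels counted by $\nu_t(B(z,r))$ have $U_\infty\in B(z,2r)$, and \eqref{eq:noconc} gives $\nu_t(B(z,r))\lesssim\eta^2r$. If $r<T^{-1/2}$, we go back to the time $t'=\min(t,r^{-2})\ge T$. At that time, these labels satisfy $q(t')\in B(z,3r)$ and $|Y(t')|\le b(t')$. Lemma \ref{Lemslab} yields
\[
\nu_t(B(z,r))\lesssim b(t')^2r^3\le b_0^2\,(r^2T)^{-\delta}r^3 .
\]
For the remaining radii we use the total mass. Thus, for $n$ large and uniformly in $t\ge T$,
\begin{equation}\label{eq:P}
\mathcal P(t)\lesssim b_0^2T^{-1/2}+\eta^2T^{1/2}+T_*\lesssim\eta\,b_0 .
\end{equation}

\medskip\noindent\textit{Step 4. Conclusion.} On $G_t$ we have $t\fa\le b$. Since $b$ increases, \eqref{eq:YZ} and \ref{ii} give
\[
(\dot{\mathcal Q})_+\lesssim\frac{t|F^\flat|+t\fp+\fa+t\fa\fh}b+\frac{t^4\fa^3\fh}{b^4}.
\]
By \ref{i}, \eqref{eq:Feps}, \ref{iv} and Fubini's theorem,
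\[
\int_{G_t}\big(t|F^\flat|+t\fp\big)\dr\m\lesssim\frac{1+\mathcal P(t)}t .
\]
Applying \eqref{eq:mean} with $p=6$, $p=3/2$ and $p=1$, we also get
\[
\int_{G_t}\fa\dr\m\lesssim\frac{b^{1/2}}t,\qquad\int_{G_t}t\fa\fh\dr\m\lesssim\frac{b^2}{t^2},\qquad\int_{G_t}t^4\fa^3\fh\dr\m\lesssim\frac{b^3}t .
\]
For $n$ large we have $b\ge1$, and \eqref{eq:exit}--\eqref{eq:P} give
\[
\m(G\setminus G_\infty)\lesssim\int_T^\infty\Big(\frac{\eta b_0}{tb}+\frac1{tb^{1/2}}+\frac b{t^2}\Big)\dr t\lesssim\eta+b_0^{-1/2}+T^{-1/2}.
\]
On $G_\infty$ we have $|Y(t)|=O(t^{\delta/2})$. Letting $n\to\infty$, the labels of $\Omega_0$ for which this fails have mass $\lesssim\eta$. As $\eta$ is arbitrary, they are negligible.
\end{proof}

\section{Modified scattering}\label{Sec5}

\subsection{Convergence of the characteristics}

\begin{Pro}\label{Proconv}
For almost every label, $Y(t)+\kappa\,\cC(V_\infty)\log t$ has a limit $Y_\infty$ as $t\to+\infty$. Moreover, $\big(\cC(V(t))-\cC(V_\infty)\big)\log t\to0$ in measure.
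\end{Pro}
\begin{proof}
For large $T$, let $G$ be the set of labels which lie in $\cR_t(t^\delta)$ and satisfy $|q(t)-U_\infty|\le t^{-1/2}$ for all $t\ge T$. By Corollary \ref{Corvel} and Proposition \ref{Probarrier}, these sets exhaust $\Omega$, up to a null set, as $T\to\infty$ and $\theta\to1$. In this proof, constants may depend on $T$.

The laws of $q(t)$ and $U(t)$ on $G$ have densities $\lesssim t^{3\delta}$. Taking $t=r^{-2}$, the law of $U_\infty$ on $G$ gives mass $\lesssim r^{3-6\delta}$ to small balls of radius $r$. Hence \eqref{eq:frost} applies to the laws of $U(t)$ and $U_\infty$, and
\[
\int_G\Big(|\FF_\varepsilon-\FF|(U(t))+|\FF_\varepsilon-\FF|(U_\infty)\Big)\dr\m\lesssim t^{3\delta-1/24}\le t^{-\delta}.
\]
On $G$, both $q(t)$ and $U(t)$ are within $2t^{-1/2}$ of $U_\infty$. By \eqref{eq:Feps}, the vectors $\J(U)\FF_\varepsilon(q)$ and $\J(U)\FF_\varepsilon(U)$ therefore differ from $\J(U_\infty)\FF_\varepsilon(U_\infty)$ by $O(t^{-1/4})$. Using \ref{i}, we obtain
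\[
\int_G\Big(\big|t^2\J(U)F^\flat-\cC(V_\infty)\big|+\big|\cC(V(t))-\cC(V_\infty)\big|\Big)\dr\m\lesssim t^{-\delta}.
\]
This proves the second assertion. Together with \eqref{eq:YZ} and \eqref{eq:e}, it also shows that the derivative of $Y+Z+\kappa\,\cC(V_\infty)\log t$ is integrable on $[T,\infty)$ for almost every label in $G$.

By \eqref{eq:ta} and \eqref{eq:e}, the function $\min(t\fa,1)^2$ converges almost everywhere on $G$. Its limit is zero because $\int_T^\infty\fa\dr t<\infty$. Thus $Z\to0$, which concludes the proof.
\end{proof}

Inserting this limit in $q(t)=U_\infty+\int_t^\infty Y(s)s^{-2}\dr s$ and $U=q-Y/t$, we obtain the expansions in \ref{A}, with $\cC$ in place of $\nabla_v\phi_\infty$ and $X_\infty=Y_\infty-\kappa\,\cC(V_\infty)$.

\subsection{Strong convergence of the distribution functions}
We fix a species, drop its index, and write $f_0=f(t_0)$. Let
\[
g(t,x,v)=f\big(t,x+t\widehat v-\kappa\,\cC(v)\log t,v\big),\qquad\Psi_t(\omega)=\big(Y(t)+\kappa\,\cC(V(t))\log t,\ V(t)\big),
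\]
where $\omega$ is now any initial point in $\R^6$. The map $\Psi_t$ is the flow followed by a shear. Up to null sets, it is thus a bijection preserving the Lebesgue measure, and $g(t)\circ\Psi_t=f_0$. By Proposition \ref{Proconv}, $\Psi_t\to(Y_\infty,V_\infty)$ in measure on $\{f_0>0\}$. This only gives weak convergence of $g(t)$. The next result excludes mixing.

\begin{Pro}\label{Promix}
Let $\omega'=\Psi_T^{-1}\Psi_{T'}(\omega)$. As $T'\ge T\to+\infty$, $\omega'\to\omega$ in Lebesgue measure on $\{f_0>0\}$.
\end{Pro}
\begin{proof}
We use the subscripts $1$ and $2$ for the characteristics issued from $\omega$ and $\omega'$, and write $[u]=u_1-u_2$. With the Lebesgue measure on $\{f_0>0\}$, both form families with phase space density at most $1$.

Fix $\theta_0<\theta$ and a large time $t_1$. We restrict $\omega$ to the set $G$ of labels for which $|U_1|\le\theta_0$ and $|Y_1|\le t^\delta/2$ for all $t\ge t_1$. These sets exhaust $\{f_0>0\}$, up to a null set, as $t_1\to\infty$ and $\theta_0\to1$. No constant below depends on $t_1$, $T$ or $T'$.

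\medskip\noindent\textit{Step 1. The two characteristics are close at time $T$.} By definition, $V_2(T)=V_1(T')$. Denoting by $\Psi^x_t$ the first component of $\Psi_t$, we also have
\[
[Y](T)=\Psi_T^x(\omega)-\Psi_{T'}^x(\omega)+\kappa\big(\cC(V_1(T'))-\cC(V_1(T))\big)\log T .
\]
Proposition \ref{Proconv} and the expansion of $U_1$ show that
\begin{equation}\label{eq:final}
|[Y](T)|+T^{7/8}|[U](T)|\to0\quad\text{in measure.}
\end{equation}
We discard a set of measure $o(1)$ so that the second characteristic lies in the interior of $\cR_T(T^\delta)$ at time $T$. Let $[\sigma,T]$ be the largest subinterval of $[t_1,T]$ ending at $T$ on which it remains in $\cR_t(t^\delta)$.

\medskip\noindent\textit{Step 2. A normal form for the difference.} On $[\sigma,T]$, set $H=\fh(X_1)+\fh(X_2)$, $H'=\fk(X_1)+\fk(X_2)$ and
\[
P=\kappa\,\J(U_1)\big(\Theta_{U_1}(t,X_1)-\Theta_{U_1}(t,X_2)\big),\qquad W=[U]-P,\qquad\widetilde Y=[X]-tW=[Y]+tP .
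\]
By \ref{ii} and \ref{iii}, $|P|\lesssim H|[X]|$ and $|P|\lesssim\fa(X_1)+\fa(X_2)$. We have
\[
\ddt[U]=\kappa\,\J(U_1)\big(F(t,X_1)-F(t,X_2)\big)+O\big(H|[U]|\big),
\]
and we apply \ref{i} at both points with the same parameter $w=U_1$. The difference of the terms $F^\flat+\Phi_w$ is $O(H'|[X]|)$. The difference of the terms $(\partial_t+U_1\cdot\nabla)\Theta_{U_1}$ cancels with a part of $\dot P$, and the rest of $\dot P$ has two sources. The mismatch of velocities at $X_2$ gives $O(|[U]||\nabla\Theta_{U_1}(X_2)|)=O(H|[U]|)$. The variation of $U_1$ gives $O(|\dot U_1|H|[X]|)=O(H^2|[X]|)$, by \ref{iii}. Therefore
\[
|\dot W|\lesssim H|W|+(H^2+H')|[X]|,\qquad\qquad\ddt\widetilde Y=P-t\dot W .
\]
Let $\mathcal N=|\widetilde Y|+t^{7/8}|W|$, so that $|[X]|\le t^{1/8}\mathcal N$. We integrate backwards from $T$ and use that the weight $t^{7/8}$ increases. Gr\"onwall's inequality gives
\[
\sup_{[\sigma,T]}\mathcal N\le\mathcal N(T)\exp\Big(C\int_\sigma^T\big(t^{1/8}H+t^{9/8}(H^2+H')\big)\dr t\Big).
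\]
By \eqref{eq:mean} and \ref{iv}, the integrals of $H$, $H^2$ and $H'$ over the labels with $\sigma\le t$ are bounded by constant multiples of $t^{-2+3\delta/2}$, $t^{-4+3\delta}$ and $t^{-9/4+9\delta/4}$. The exponent is thus bounded in $L^1(G)$. Next, \eqref{eq:e} shows that $T\fa(T,X_i(T))\to0$ in $L^1(G)$, so that $\mathcal N(T)\to0$ in measure by \eqref{eq:final}. Hence
\begin{equation}\label{eq:N}
\sup_{[\sigma,T]}\mathcal N\to0\quad\text{in measure.}
\end{equation}

\medskip\noindent\textit{Step 3. The second characteristic does not exit.} By \eqref{eq:ta}, \eqref{eq:e} and \eqref{eq:N}, outside a set of measure $O(t_1^{-1/20})+o(1)$ we have $t\fa(t,X_i)\le1$ and $\mathcal N\le1$ on $[\sigma,T]$. Then $t|P|\lesssim1$, so that $|[Y]|\lesssim1$ and $|[U]|\lesssim t^{-7/8}$. If $t_1$ is large, the second characteristic lies in the interior of $\cR_\sigma(\sigma^\delta)$ at time $\sigma$. This forces $\sigma=t_1$.

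At the fixed time $t_1$, the function $H$ is bounded, and $|[X]|+|[U]|\le C(t_1)\,\mathcal N(t_1)\to0$ in measure. The flow from $t_1$ to $t_0$ is continuous, so $\omega'-\omega\to0$ in measure outside the exceptional set. We conclude by letting $t_1\to\infty$ and then $\theta_0,\theta\to1$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Th1}]
The functions $g(T)$ and $g(T')$ are nonnegative and have the same integral. Changing variables by $\Psi_{T'}$, we get
\[
\|g(T')-g(T)\|_{L^1}=2\int\big(g(T')-g(T)\big)_+=2\int_{\{f_0>0\}}\big(f_0(\omega)-f_0(\omega')\big)_+\dr\omega .
\]
This tends to zero by Proposition \ref{Promix}, as $f_0$ is bounded, uniformly continuous and compactly supported. Thus $g(t)$ converges in $L^1$ to some $f_\infty$. Since $0\le g\le\|f_0\|_{L^\infty}$, it converges in every $L^p$ with $p<\infty$. Each $g(t)$ is equimeasurable with $f_0$, and so is the strong limit $f_\infty$.

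Finally, $f_\infty\dr x\dr v$ is the image of $f_0\dr x\dr v$ under $(Y_\infty,V_\infty)$. Summing over the species, the image of $\kappa\m$ under $V_\infty$ is $Q\dr v$. Therefore $\cC=\nabla_v\phi_\infty[Q]$ by \eqref{eq:ident}, and \ref{A}--\ref{C} follow.
\end{proof}

\section{The Vlasov--Poisson system}\label{Sec6}

We now prove Theorem \ref{Th2}. We keep the previous notation, with
\[
U=V,\qquad F=E,\qquad\J(w)F=E,\qquad\KK(q,u)=\frac{q-u}{4\pi|q-u|^3},\qquad\ell=(X\times V)_3 .
\]
The parameters $\theta_0<\theta$ and $\theta'$ are now arbitrary positive numbers, which tend to $+\infty$ instead of $1$. Equations \eqref{eq:char} and the estimates \eqref{eq:energy}, \eqref{eq:mean}, \eqref{eq:Feps}, \eqref{eq:frost} still hold, and \eqref{eq:ident} holds with $\phi_\infty=\Delta^{-1}Q$. Sections \ref{Sec4} and \ref{Sec5} use nothing else than these facts, the conservation of $\ell$, and the three results that we now verify.

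\begin{itemize}
\item \emph{Proposition \ref{Prodil} and Corollary \ref{Corvel}.} From $\int\rho\,x\cdot E\dr x=\frac12\|E\|_{L^2}^2$ and $\ddt\|E\|_{L^2}^2=-2\int j\cdot E\dr x$, one obtains the identity of \cite{IR,Pe},
\[
\ddt\Big(\frac1t\int_\Omega|Y|^2\dr\m+t\|E\|_{L^2}^2\Big)=-\frac1{t^2}\int_\Omega|Y|^2\dr\m .
\]
It gives the required bounds on $Y$ and $D$, and shows that $t^2E(t,t\,\cdot)$ is bounded in $L^2$.
\item \emph{Lemma \ref{Lemweak}.} We have $\int t^2E(t,tq)\zeta(q)\dr q=-\int_\Omega\kappa\,(\nabla\Delta^{-1}\zeta)(q(t))\dr\m$. The function $\nabla\Delta^{-1}\zeta$ is Lipschitz with constant $\lesssim\|\zeta\|_{C^2}$, so the estimate follows from \eqref{eq:q}.
\item \emph{Proposition \ref{Pronf}.} We take $F^\flat=\varphi_R*E$, $\Theta_w=0$, $\Phi_w=E-F^\flat$ and $S=\varrho$, and we define $\fp$ and $\fk$ as before. Their bounds follow from the same kernel estimate and from $\|\nabla E\|_{L^{4/3}}\lesssim\|\varrho\|_{L^{4/3}}$. We may take $\fa=\fh=0$. Indeed, the inequality $|F|\le\fh$ was only used for terms coming from the dependence of $\J$ and $\Theta_w$ on $w$, and these are now absent.
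\end{itemize}

Sections \ref{Sec4} and \ref{Sec5} then apply with $\mathcal F=Z=P=0$. This proves Theorem \ref{Th2}. \hfill$\square$

\end{document}
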